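\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}

\def\ep{{\varepsilon}}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\vp{\varphi}

\newtheorem{theo}{\textbf{Theorem}}[section]
\newtheorem{lem}[theo]{\textbf{Lemma}}
\newtheorem{prop}[theo]{\textbf{Proposition}}
\newtheorem{cor}[theo]{\textbf{Corollary}}
\newtheorem{assumption}[theo]{\textbf{Assumption}}
\newtheorem{rem}[theo]{\textbf{Remark}}

\title{Arbitrary tails and traveling waves almost everywhere in monostable reaction diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe invasions governed by $\partial_tu=\Delta u+f(u)$, with $f$ monostable, for completely arbitrary initial data. Such solutions may accelerate, have no spreading speed, or keep non planar level sets forever. We prove that, outside a set of points of density zero, the invasion is nevertheless carried out by a planar traveling wave. The direction of the wave and its speed, which lies in $[c^*,+\infty]$, depend on the point and are given by the gradient of the arrival time. The estimate is uniform with respect to the initial data. On the line, $f$ may be arbitrarily degenerate at zero, so that every weak Allee effect is allowed. In higher dimension we cover all nondegenerate $f$, without KPP assumption, and Allee effects such as $s^\beta(1-s)$ with $\beta$ below the Sobolev exponent. The proof relies on a Liouville theorem for the statistics of the solution seen from its front.
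\end{abstract}

\section{Introduction}\label{s:intro}

The subject of this work is the {\it local shape}, for large times, of the solutions of the monostable equation
\begin{equation}\label{eq}
\partial_tu=\Delta u+f(u),\quad t>0,\ x\in\R^N,
\end{equation}
when nothing is assumed on the initial data except $0\le u_0\le1$. Since \cite{Fis,KPP}, invasions have been understood through traveling waves. Convergence to a wave, however, requires a well prepared tail, and it fails for heavy or oscillating ones. We show that traveling waves still describe {\it every} invasion at {\it almost every} point, provided that the wave may depend on the point and that the solution of $u'=f(u)$ is counted as a wave of infinite speed.

\medskip

\noindent{\bf Light tails, heavy tails and Allee effect.} On the line, when $f'(0)>0$, front-like data with a steep or a precise exponential decay converge to a single wave \cite{KPP,Uch,Bra}. We refer to \cite{DGM,Pol} for much more general nonlinearities. For heavy tails and Fisher-KPP nonlinearities, Hamel and Roques \cite{HRoq} proved that the level sets accelerate. For regular tails the solution moreover flattens, see also \cite{GHR,Hen}. Alfaro \cite{Alf} studied the weak Allee effect $f(s)\sim rs^\beta$, $\beta>1$, and showed that a tail $x^{-\alpha}$ produces acceleration exactly when $\beta<1+1/\alpha$. Nonlinear diffusion and logarithmic degeneracies are treated in \cite{AG,BCZ}.

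In these works the tail is compared with a model tail. When it oscillates between several models, the behavior is irregular and there may be no spreading speed at all \cite{Yan,HNad}.

\medskip

\noindent{\bf General initial data in $\R^N$.} Compactly supported data become locally planar, by the reflection argument of Jones \cite{Jon}. For Fisher-KPP nonlinearities, Hamel and Rossi \cite{HRos} extended this to indicator functions of convex sets, and of some more general sets. They also showed that it fails for V-shaped sets. In periodic media, front profiles are known to appear along some sequences of times and points \cite{GuoHR}.

The possible local limits of $u$ are entire solutions, that is solutions defined for all $t\in\R$. For concave $f$ they form an infinite dimensional family \cite{HN99,HN01}, which Guo, Wang and Zhou \cite{GWZ} have recently identified with the closure of the finite mixtures of waves. Planar waves are only a finite dimensional part of this family.

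\medskip

\noindent{\bf A statistical point of view.} We only look for the limits which occur with positive frequency. To this end we pick a point at random in a large ball, and observe $u$ when the front reaches this point. In the limit we get a random entire solution whose law is invariant under translations along its own front, and we prove that it is a planar wave. Invariant measures were used for parabolic equations on unbounded domains by Gallay and Slijep\v cevi\'c \cite{GS,Sli}, in a fixed frame. Here the frame is the front itself, whose position is unknown. To our knowledge, our main result is new even for $N=1$ and $f(s)=s(1-s)$.

\section{Assumptions and main results}\label{s:results}

The initial data is any measurable $u_0:\R^N\to[0,1]$. All solutions of \eqref{eq} take their values in $[0,1]$. The two following assumptions are in force in the whole paper.

\begin{assumption}(Monostable nonlinearity)\label{ass:f}
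The function $f$ belongs to $C^{1,a}([0,1])$ for some $0<a\le1$, and
$$
f(0)=f(1)=0,\quad f>0\ \text{ in }(0,1),\quad f'(1)<0.
$$
\end{assumption}

\begin{assumption}(Behavior at zero in higher dimension)\label{ass:zero}
If $N=1$, nothing more is required. If $N\ge2$, then either $f'(0)>0$, or
\begin{equation}\label{allee}
f'(s)\sim r\beta s^{\beta-1}\ \text{ as } s\to0,\qquad r>0,\quad\beta>1,\quad (N-2)\beta<N+2,
\end{equation}
and $0$, $1$ are the only steady states of \eqref{eq}.
\end{assumption}

The condition on steady states is automatic when $(N-2)\beta\le N$, in particular for $N=2$. Indeed, by \eqref{invasion} below, a steady state other than $1$ stays away from $1$, and $-\Delta w\ge cw^\beta$ has no positive solution in this range. By \cite{LZ}, the condition also holds when $N\geq 3$ and $f(s)/s^{\frac{N+2}{N-2}}$ is decreasing. Hence the model $f(s)=rs^\beta(1-s^\delta)$ of \cite{Alf} is covered for all $\beta\ge1$ if $N\le2$, and for $1\le\beta<\frac{N+2}{N-2}$ if $N\ge3$.

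Let $c^*>0$ be the minimal speed of traveling waves \cite{AW}. We label the waves by their {\it slowness} $p\in\R^N$. For $|p|\le1/c^*$, and only then, the problem
\begin{equation}\label{wave}
\vp'=|p|^2\vp''+f(\vp),\quad 0<\vp<1,\quad\vp(-\infty)=0,\quad\vp(+\infty)=1
\end{equation}
has a solution $\vp_p$. It is unique up to shifts, and $\vp_p'>0$. The function $\vp_p(t-p\cdot x)$ is the planar wave of speed $1/|p|$ and direction $p/|p|$. For $p=0$ it is the flat solution of $u'=f(u)$.

By \cite{AW}, there are $\theta\in(0,1)$ and $\rho>0$ such that the solution starting from $\theta\mathbf 1_{B_\rho}$ converges to $1$ in a linearly growing ball. We fix $\lambda_0\in(0,1)$ so close to $1$ that $u(t_0,x_0)\ge\lambda_0$, with $t_0\geq 1$, implies $u(t_0-\frac12,\cdot)\ge\theta$ in $B_\rho(x_0)$. This is possible by the Harnack inequality for $1-u$. There are thus $\gamma>0$ and constants $C_\lambda$ such that, for all $\lambda\in(0,1)$,
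\begin{equation}\label{invasion}
t_0\ge1,\ u(t_0,x_0)\ge\lambda_0\quad\Longrightarrow\quad u(t,x)\ge\lambda\ \text{ for } t\ge t_0+\frac{|x-x_0|}\gamma+C_\lambda.
\end{equation}
We normalize the waves by $\vp_p(0)=\lambda_0$, and define the {\it arrival time}
$$
T(x):=\inf\{t\ge1:\ u(t,x)\ge\lambda_0\}.
$$
By \eqref{invasion}, either $T\equiv+\infty$, or $T$ is finite everywhere and $u\to1$ locally uniformly. In the second case we say that $u$ invades. A point $x$ with $1/\ep<T(x)<+\infty$ is called {\it $\ep$-regular} if there is $|p|\le1/c^*$ such that
$$
\big|u(T(x)+t,x+y)-\vp_p(t-p\cdot y)\big|\le\ep\quad\text{ for }|t|+|y|\le1/\ep .
$$
Here is our main result.

\begin{theo}(Traveling waves almost everywhere)\label{th:main}
For any $\ep>0$ there is $R>0$ such that, for any initial data and any ball $B\subset\R^N$ of radius at least $R$,
$$
\big|\{x\in B:\ R\le T(x)<+\infty,\ x\text{ is not $\ep$-regular}\}\big|\le\ep|B|.
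$$
\end{theo}

The number $R$ depends neither on $u_0$ nor on the center of $B$. In particular, the local one dimensional symmetry studied in \cite{HRos} holds at most points for every initial set.

The wave can be read on the arrival time. Let $p(x)$ be the projection of the discrete gradient $(T(x+e_i)-T(x))_{1\le i\le N}$ on the closed ball of radius $1/c^*$. We say that $\mathcal N\subset\R^N$ has density zero if $|\mathcal N\cap B_R|=o(R^N)$.

\begin{cor}(Any tail)\label{cor:tail}
Assume that $u_0(x)\to0$ as $|x|\to\infty$ and that $u$ invades. Then there is a set $\mathcal N$ of density zero such that, as $|x|\to\infty$ outside $\mathcal N$,
\begin{equation}\label{conv}
u(T(x)+t,x+y)-\vp_{p(x)}(t-p(x)\cdot y)\to0,\qquad T(x+y)-T(x)-p(x)\cdot y\to0,
\end{equation}
locally uniformly in $(t,y)$.
\end{cor}

In the front-like setting of \cite{HRoq,Alf}, this relates the global rate of the invasion to its local shape.

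\begin{cor}(Front-like data on the line)\label{cor:line}
Let $N=1$, $\liminf_{-\infty}u_0>0$ and $u_0(+\infty)=0$. Then \eqref{conv} holds as $x\to+\infty$ outside a set of density zero, and $T(x)=\int_0^xp(y)\,dy+o(x)$. Moreover:
\begin{itemize}
\item[(i)] $T(x)/x\to1/c^*$ if and only if $p(x)\to1/c^*$ outside a set of density zero.
\item[(ii)] If $u_0$ is nonincreasing, then the solution accelerates, that is $T(x)/x\to0$, if and only if $p(x)\to0$ outside a set of density zero.
\item[(iii)] If $x=O(T(x))$ as $x\to+\infty$ then, as $t\to+\infty$ outside a set of times of density zero,
$$
\sup_{x:\,u(t,x)=\lambda_0}\ \ \inf_{|p|\le1/c^*}\ \ \sup_{|y|\le M}\big|u(t,x+y)-\vp_p(-py)\big|\to0,\quad\forall M>0.
$$
\end{itemize}
\end{cor}

Item (iii) applies to the regime without acceleration of \cite{Alf}, including the borderline case $\beta=1+1/\alpha$, however much the tail oscillates.

\begin{rem}
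The exceptional set cannot be removed from Theorem \ref{th:main}. Indeed, let $U$ be an entire solution made of two merging fronts \cite{HN99}, and let $u_0=U(-n,\cdot)$. Then $T(0)\to+\infty$ as $n\to\infty$, while $0$ is not $\ep$-regular if $\ep$ is small.

Our proof is by compactness and gives no rate for $R$ in terms of $\ep$. We also do not know whether Assumption \ref{ass:zero} can be dropped when $N\ge2$.
\end{rem}

The rest of the paper proceeds as follows. Section \ref{s:stat} reduces all the above results to a Liouville theorem for random fronts with a mean slowness $p$. In Section \ref{s:critical} we show that $|p|\le1/c^*$ and settle the case of equality. Section \ref{s:line} treats any degenerate $f$ on the line. When $|p|<1/c^*$, we show in Section \ref{s:barrier} that the front is determined by its tail. We then identify the tail, in Section \ref{s:nondeg} when $f'(0)>0$ and in Section \ref{s:allee} under \eqref{allee}.

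\section{The solution seen from its front}\label{s:stat}

\subsection{Reduction to a Liouville theorem}

Let $u$ invade. By \eqref{invasion} we have $|T(x)-T(y)|\le|x-y|/\gamma+C_{\lambda_0}$. Mollifying $T$ and subtracting a constant, we get a smooth function $\tau$ such that
$$
\tau<T\le\tau+C_0,\qquad|\nabla\tau|\le C_0,\qquad|D^2\tau|\le C_0,
$$
with $C_0$ independent of $u_0$. We also take $C_0$ larger than the Lipschitz constant of all solutions in $\{t\ge1\}$.

Let $\mathcal Y$ be the set of pairs $(U,\sigma)$ such that $U:\R^{1+N}\to[0,1]$, $\sigma:\R^N\to\R$ and $\nabla\sigma$ are $C_0$-Lipschitz, and $\sigma(0)=0$. It is a compact metrizable space for the locally uniform convergence, on which $\R^N$ acts continuously by
$$
\Theta_y(U,\sigma):=\big(U(\sigma(y)+\cdot,y+\cdot),\ \sigma(y+\cdot)-\sigma(y)\big).
$$
The solution seen from the front at $x$ is the pair
$$
\omega_x:=\big(u(\max(1,\tau(x)+\cdot),x+\cdot),\ \tau(x+\cdot)-\tau(x)\big)\in\mathcal Y,
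$$
and $\Theta_y\omega_x=\omega_{x+y}$. The limits of such pairs as $\tau(x)\to+\infty$ belong to the closed invariant set $\mathcal X$ of those $(u,\tau)\in\mathcal Y$ for which $u$ is an entire solution and
\begin{equation}\label{X}
u\le\lambda_0\ \text{ for }t\le\tau(x),\qquad u\ge\lambda\ \text{ for }t\ge\tau(x)+C_0+C_\lambda,\quad\forall\lambda\in(0,1).
\end{equation}
In particular $0<u<1$ for these pairs.

\begin{theo}(Ergodic fronts are planar)\label{th:liouville}
Let $\PP$ be an ergodic $\Theta$-invariant probability measure on $\mathcal X$. Then, almost surely, $u$ is a time translate of a wave $\vp_p(t-p\cdot x)$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{th:main}.} Let $\mathcal O$ be the set of $(U,\sigma)\in\mathcal Y$ for which there is $p$ such that
$$
|U(s+t,y)-\vp_p(t-p\cdot y)|<\ep\quad\text{ whenever } s\in[0,C_0],\ U(s,0)=\lambda_0,\ |t|+|y|\le1/\ep .
$$
This set is open, and it contains the pairs for which $U$ is a translate of a wave. If $\omega_x\in\mathcal O$ and $T(x)>1+1/\ep$, then $x$ is $\ep$-regular.

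Assume that the conclusion fails for every $R=n$, with a solution $u_n$ and a ball $B^n$. Let $\chi\geq 0$ be Lipschitz, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,+\infty)$. With obvious notation, put
$$
\mu_n:=\frac1{|B^n|}\int_{B^n}\chi\Big(\frac{\tau_n(x)}n\Big)\delta_{\omega^n_x}\,dx .
$$
Let $\mu$ be a weak limit point of $(\mu_n)$. It is supported in $\mathcal X$. It is invariant, because the radius of $B^n$ tends to infinity and the gradient of the weight is $O(1/n)$. Since $\mathcal Y\setminus\mathcal O$ is closed, $\mu(\mathcal Y\setminus\mathcal O)\ge\ep$. But Theorem \ref{th:liouville} and the ergodic decomposition give $\mu(\mathcal Y\setminus\mathcal O)=0$. \qed

\medskip

\noindent{\bf Proof of Corollaries \ref{cor:tail} and \ref{cor:line}.} Let $L:=\|f'\|_\infty$. Since $u\le e^{Lt}e^{t\Delta}u_0$, we have $T(x)\to+\infty$ as $|x|\to\infty$, or as $x\to+\infty$ in the front-like case. In the latter case $u$ invades and $T$ is bounded on $(-\infty,0]$, by comparison with the ODE near $-\infty$. Theorem \ref{th:main} and a diagonal argument give a set $\mathcal N$ of density zero outside which $x$ is $o(1)$-regular.

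Let $x_n\to\infty$ outside $\mathcal N$ and assume, up to extraction, that the associated slownesses tend to some $p$. By parabolic compactness and uniqueness in \eqref{wave}, $\vp_p$ is continuous with respect to $p$. Hence $u(T(x_n)+t,x_n+y)\to\vp_p(t-p\cdot y)$ locally uniformly. The left side equals $\lambda_0$ at $t=T(x_n+y)-T(x_n)$, which is locally bounded and must therefore tend to $p\cdot y$. Thus $p(x_n)\to p$, and \eqref{conv} follows.

On the line, $T(x)=\int_0^x(T(y+1)-T(y))\,dy+O(1)=\int_0^xp+o(x)$. Then (i) follows from $p\le1/c^*$, and (ii) from $p\ge0$. For (iii), note that $u(t,x)=\lambda_0$ and $t\geq 1$ imply $|t-T(\lfloor x\rfloor)|\le C$. We discard the times which are within distance $C$ of some $T(n)$, where $n\in\mathbb N$ and $[n,n+1]\subset\mathcal N$. Since $n=O(T(n))$, they have density zero. At the other large times, each point of the level set is within distance $1$ of a point outside $\mathcal N$, and \eqref{conv} applies. \qed

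\subsection{Averaging along the front}

It remains to prove Theorem \ref{th:liouville}. From now on $\PP$ is fixed and $(u,\tau)\in\mathcal X$ has law $\PP$. We define the {\it mean slowness} $p:=\EE\nabla\tau(0)$. By the ergodic theorem, almost surely $\nabla\tau(R\,\cdot)\rightharpoonup p$ as $R\to\infty$. Since $\tau$ is Lipschitz, this gives
\begin{equation}\label{slope}
\tau(x)=p\cdot x+o(|x|)\quad\text{ as }|x|\to\infty .
\end{equation}

Let $\chi\in C_c^\infty(\R)$ be even, equal to $1$ near $0$ and nonincreasing on $\R_+$. We put
$$
\mathcal A_M[h]:=\EE\int_\R\chi(t/M)h(t,0)\,dt,\qquad\mathcal A[h]:=\lim_{M\to\infty}\mathcal A_M[h].
$$
Let $w$ be a $C^1$ function of $(u,\partial_tu,\nabla u)$. By Schauder estimates, $w$ is bounded in $C^1(\R^{1+N})$. The random field $x\mapsto\int\chi(\frac{t-\tau(x)}M)w(t,x)\,dt$ is stationary, so that its gradient has mean zero. This and an integration by parts in time yield
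\begin{equation}\label{av0}
\mathcal A_M[\nabla w]=\EE\Big[\nabla\tau(0)\int\chi'(s)w(Ms,0)\,ds\Big],\qquad
\mathcal A_M[\partial_tw]=-\EE\int\chi'(s)w(Ms,0)\,ds .
\end{equation}
Hence, if $w(t,0)$ almost surely tends to deterministic limits $w^\pm$ as $t\to\pm\infty$, then
\begin{equation}\label{av}
\mathcal A[\nabla w]=-(w^+-w^-)\,p,\qquad\mathcal A[\partial_tw]=w^+-w^- .
\end{equation}

\section{Fronts of minimal speed}\label{s:critical}

Here we only use Assumption \ref{ass:f}. Formally, a front moves at a speed equal to the total amount of reaction across it, so that a flatter front is a faster one. We show that no entire solution is steeper than the slowest wave. A front of speed $c^*$ is then forced to be this wave.

Let $P_*(\lambda)$ be the modulus of the gradient of the wave of speed $c^*$ at the level $\lambda$. Then
\begin{equation}\label{Pstar}
P_*'=c^*-\frac f{P_*}\ \text{ in }(0,1),\quad P_*(0)=P_*(1)=0,\quad\text{ so that }\int_0^1\frac f{P_*}=c^* .
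\end{equation}
On the line, the next lemma is the steepness property of \cite{KPP,DGM}. We prove it by the method of Modica \cite{Mod}, see \cite{BG} for parabolic versions.

\begin{lem}(The slowest wave is the steepest)\label{lem:steep}
Any entire solution satisfies $|\nabla u|\le P_*(u)$.
\end{lem}

\begin{proof}
Fix $0<c<c^*$. For $m>0$, let $Q_m$ solve
\begin{equation}\label{Q}
Q'=2c\sqrt Q-2f
\end{equation}
backward from $Q(1)=m$. Since $Q'<0$ at a zero of $Q$ in $(0,1)$, $Q_m$ exists on $[0,1]$ and is positive on $(0,1]$. As $m\downarrow0$ it decreases to a solution $Q_0\ge0$ with $Q_0(1)=0$, which is positive in $(0,1)$ for the same reason. Also $Q_0(0)>0$, since there is no wave of speed $c$. Thus $Q_m>0$ on $[0,1]$. Moreover $Q_m$ is continuous in $m$ and tends to $+\infty$ as $m\to+\infty$.

Let $m$ be the infimum of the $m'>0$ such that $|\nabla u|^2\le Q_{m'}(u)$ everywhere, and assume $m>0$. With $Q=Q_m$, the function $W:=|\nabla u|^2-Q(u)$ has supremum $0$. Replacing $u$ by a limit of translates, we may assume $W(0,0)=0$. We compute
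$$
\partial_tW-\Delta W=(2f'+Q'')|\nabla u|^2-2|D^2u|^2-Q'f .
$$
From $2D^2u\nabla u=\nabla W+Q'\nabla u$ we get $2|D^2u|^2\ge\frac12Q'^2+Q'\nabla u\cdot\nabla W/|\nabla u|^2$ where $\nabla u\ne0$. By \eqref{Q} and its derivative $2f'+Q''=cQ'/\sqrt Q$, it follows that
$$
\partial_tW-\Delta W+\frac{Q'\nabla u}{|\nabla u|^2}\cdot\nabla W\le\frac{cQ'}{\sqrt Q}\,W .
$$
This holds near any zero of $W$. By the strong maximum principle, the zero set of $W(0,\cdot)$ is open and closed. Hence $|\nabla u(0,\cdot)|^2\ge\min Q>0$ in $\R^N$, which is impossible for a bounded function. Therefore $|\nabla u|^2\le Q_0(u)$.

As $c\uparrow c^*$, a subsequence of the functions $Q_0$ converges to a nonnegative solution of \eqref{Q} with $c=c^*$ and $Q(1)=0$. The modulus of the difference of two solutions of \eqref{Q} is nondecreasing, so that this limit is $P_*^2$.
\end{proof}

\begin{prop}(Mass balance)\label{prop:critical}
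Almost surely $u(-\infty,0)=0$, and
\begin{equation}\label{mass}
\EE\int_\R f(u(t,0))\,dt=1 .
\end{equation}
Moreover $|p|\le1/c^*$, and Theorem \ref{th:liouville} holds if $|p|=1/c^*$.
\end{prop}

\begin{proof}
By \eqref{av0}, $\mathcal A_M[f(u)]=\mathcal A_M[\partial_tu-\Delta u]$ is bounded. Hence the Lipschitz function $f(u(\cdot,0))$ is almost surely integrable, and \eqref{X} gives $u(-\infty,0)=0$, $u(+\infty,0)=1$. By Lemma \ref{lem:steep}, $\nabla u(\pm\infty,0)=0$. Then \eqref{av} gives \eqref{mass}.

For $k\in C_c(0,1)$, formula \eqref{av} with $w=\int_0^uk$ reads $\mathcal A[k(u)\nabla u]=-p\int_0^1k$. We let $k\geq 0$ increase to $f/P_*$. By Lemma \ref{lem:steep} the integrand is dominated by $f(u)$, and \eqref{Pstar} gives
$$
\EE\int_\R f(u)\frac{\nabla u}{P_*(u)}(t,0)\,dt=-c^*p .
$$
In view of \eqref{mass}, we get $c^*|p|\le1$. In case of equality, $\nabla u=-P_*(u)p/|p|$ almost surely on $\{x=0\}$, hence everywhere by invariance and continuity. This means that $z:=\vp_p^{-1}(u)$ satisfies $\nabla z=-p$. Then \eqref{eq} and \eqref{wave} give $\partial_tz=1$.
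\end{proof}

\section{Any Allee effect on the line}\label{s:line}

We now prove Theorem \ref{th:liouville} when $N=1$ and $f'(0)=0$. For $e\in\R^2\setminus\{0\}$, the derivative $v_e:=e_1u_t+e_2u_x$ is a bounded and Lipschitz solution of
$$
v_t=v_{xx}+Vv,\qquad V:=f'(u).
$$
We want one of these derivatives to vanish identically. The point is that the positive part of $V$ is small away from the front, so that narrow nodal domains cannot survive for long. By a nodal domain we mean a connected component of $\{v\ne0\}\subset\R^2$. We count them by Carleman's classical method.

\begin{lem}(Few nodal domains)\label{lem:few}
Almost surely, for all $e$ and all $\delta>0$, the number of nodal domains of $v=v_e$ which meet $\{|v|\ge\delta\}\cap[-R,R]^2$ is $o(R)$ as $R\to\infty$.
\end{lem}

\begin{proof}
Since $f'(0)=0$ and $f'(1)<0$, $f(u)$ is bounded below by a positive constant on $\{V>\ep\}$. By \eqref{mass} and the ergodic theorem, the area of $\{V>\ep\}\cap\{|x|\le2R\}$ is thus at most $C_\ep R$ for large $R$.

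Assume that there are at least $\kappa R$ such domains, for some $\kappa>0$ and arbitrarily large $R$. Put $\kappa':=(1+48/\kappa)^{-2}$ and choose $\alpha,\ep>0$ with $4\alpha^2+2\ep\le\min(\alpha,\kappa'/2)$. For a nodal domain $\Omega$, let $m(t)$ and $m_\ep(t)$ be the lengths of the slices at time $t$ of $\Omega$ and of $\Omega\cap\{V>\ep\}$, within $|x|\le2R$. As the domains are disjoint, one of them satisfies
$$
\int_{-2R}^{2R}m\le\frac{48R}\kappa,\qquad\int_{-2R}^{2R}m_\ep\le\frac{3C_\ep}\kappa .
$$
For $|x|\le2R$ let $\zeta(x):=\min(1,e^{-\alpha(|x|-R-1)})-e^{-\alpha(R-1)}$, and let $\zeta=0$ elsewhere. Put $w:=\zeta v\mathbf 1_\Omega$ and $Y(t):=\int w^2dx$. Integrating by parts on each interval of the slice, we get
$$
\tfrac12Y'=-\|w_x\|_2^2+\int\zeta'^2v^2\mathbf 1_\Omega+\int Vw^2 .
$$
The second term is at most $2\alpha^2Y+CRe^{-2\alpha R}$. Since $\|w\|_\infty^2\le Y^{1/2}\|w_x\|_2$, the third one is at most
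$$
\ep Y+C\min\big(Y,\,m_\ep Y^{1/2}\|w_x\|_2\big)\le\ep Y+\tfrac12\|w_x\|_2^2+Cm_\ep Y .
$$
Last, $\|w_x\|_2^2\ge(1+m)^{-2}Y$ by the Poincar\'e inequality. Hence
$$
Y'\le\big(4\alpha^2+2\ep+Cm_\ep-(1+m)^{-2}\big)Y+CRe^{-2\alpha R}.
$$
Let $(t_1,x_1)\in\Omega\cap[-R,R]^2$ be such that $|v(t_1,x_1)|\ge\delta$. By Jensen's inequality, $\int_{t_1-R}^{t_1}(1+m)^{-2}\ge\kappa'R$. Gronwall's lemma on $[t_1-R,t_1]$ then gives $Y(t_1)\le CRe^{-\kappa'R/2}+CR^2e^{-\alpha R}$. But $v$ is Lipschitz, so that $Y(t_1)\ge c(\delta)>0$. This is a contradiction for large $R$.
\end{proof}

We say that a nodal domain $\Omega$ {\it dies} if $\Omega\cap\{t\ge t_0\}$ is nonempty and bounded for some $t_0$. We then call this set a cap of $\Omega$.

\begin{lem}(No domain dies)\label{lem:nodeath}
For each $e$, almost surely no nodal domain of $v_e$ dies.
\end{lem}

\begin{proof}
Otherwise there are $M,\delta>0$ such that, with positive probability, some cap is contained in $[-M,M]^2$ and meets $\{|v_e|\ge\delta\}$. By the ergodic theorem, for a positive fraction of the points $x\in[0,R]$ there is such a cap in $(\tau(x),x)+[-M,M]^2$. Two caps of the same domain are nested. Hence points at distance larger than $2M$ give different domains, which contradicts Lemma \ref{lem:few}.
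\end{proof}

\begin{lem}(No multiple zero)\label{lem:simple}
Almost surely, for every $e$, either $v_e\equiv0$ or $v_e$ and $\partial_xv_e$ have no common zero.
\end{lem}

\begin{proof}
Assume that $v_e\not\equiv0$ has a multiple zero. By Angenent's theorems \cite{Ang}, there is a rectangle $\mathcal R=[t_-,t_+]\times I$ around this zero with the following properties. The function $v_e$ does not vanish on $[t_-,t_+]\times\partial I$. In $I$, it has at least two zeros at time $t_-$ and at most one at time $t_+$, all of them being simple. These properties persist for $v=v_{e'}$, with $e'\in\mathbb Q^2$ close to $e$. By Lemma \ref{lem:nodeath}, it is enough to show that a nodal domain of $v$ dies.

Let $\Gamma$ be the union of the top and the lateral sides of $\mathcal R$. It meets at most two components of $\{v\ne0\}\cap\mathcal R$. Take three consecutive nodal intervals at time $t_-$, and let $D_1,D_2,D_3$ be their components. If $D_2$ meets $\Gamma$, it separates $D_1$ from $D_3$, so that the three components are distinct. In any case one of them, say $D$, does not meet $\Gamma$. It is then a bounded component of $\{v\ne0\}\cap\{t\ge t_-\}$. Let us assume that $v>0$ in $D$.

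If $D$ were not a cap of its nodal domain, a simple arc in $\{v>0\}$, lying in $\{t<t_-\}$ except for its ends, would join a point $(t_-,x_1)\in D$ to a point $(t_-,x_2)\notin D$. The maximum principle, in the region enclosed by this arc and by the segment between its ends, gives $v>0$ on the segment. This contradicts $(t_-,x_2)\notin D$.
\end{proof}

We can now conclude. The Wronskian $\mathcal W:=u_xu_{xt}-u_tu_{xx}$ satisfies, for $k\in C^1_c(0,1)$,
$$
k(u)\mathcal W=\partial_t\big(k(u)u_x^2\big)-\partial_x\big(k(u)u_xu_t\big),
$$
so that $\mathcal A[k(u)\mathcal W]=0$ by \eqref{av}. The events $\{\mathcal W>0\text{ in }\R^2\}$ and $\{\mathcal W<0\text{ in }\R^2\}$ are invariant, and the choice of a nontrivial $k\ge0$ shows that neither has probability one. Hence $\mathcal W$ almost surely has a zero. At this point some $v_e$ has a multiple zero, so that $v_e\equiv0$ by Lemma \ref{lem:simple}. Since $u(\cdot,0)$ goes from $0$ to $1$, we get $u=\psi(t-qx)$ for some $q$, where $\psi$ solves \eqref{wave} with $p=q$. \qed

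\section{Fast fronts are determined by their tail}\label{s:barrier}

In the rest of the paper $|p|<1/c^*$, and one of the two conditions listed in Assumption \ref{ass:zero} holds. We work with a pair $(u,\tau)\in\mathcal X$ satisfying \eqref{slope}, and we write $p^2=|p|^2$, $\vp=\vp_p$, $\langle x\rangle=(1+|x|^2)^{1/2}$.

We use classical facts on waves which are faster than $c^*\geq 2\sqrt{f'(0)}$, see \cite{AW,HadR,Uch}. The function $g:=\vp''/\vp'$ is bounded. At $-\infty$ it tends to the smallest root $g_0$ of $g_0=p^2g_0^2+f'(0)$, and $2p^2g_0<1$. At $+\infty$ it tends to $-\nu$, where $\nu>0$ solves $\nu+p^2\nu^2=-f'(1)$. As $z\to-\infty$,
\begin{equation}\label{tails}
\vp(z)\sim Ce^{g_0z}\ \text{ if }f'(0)>0,\qquad
\vp(z)\sim\kappa|z|^{-b}\ \text{ and }\ \vp'\sim f(\vp)\ \text{ under \eqref{allee}},
\end{equation}
where from now on $b:=\frac1{\beta-1}$ and $\kappa:=(b/r)^b$.

We measure the advance of $u$ on the wave by
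$$
Z:=z-\ell,\qquad\text{ where }\quad z:=\vp^{-1}(u),\quad\ell:=t-p\cdot x .
$$
In these variables \eqref{eq} reads
\begin{equation}\label{eqz}
\mathcal Lz:=\partial_tz-\Delta z-1-g(z)\big(|\nabla z|^2-p^2\big)=0 .
\end{equation}
For $0<\theta<1$ and $K>0$, the tail region at time $-S$ is
$$
A_S=A_S(\theta,K):=\{(-S,x):\ |x|\le KS,\ \ell(-S,x)\le-\theta S\}.
$$

\begin{prop}(From the tail to the front)\label{prop:tail}
Let $k\in\R$.
\begin{itemize}
\item[(i)] If $\limsup_{S\to\infty}\sup_{A_S}Z\le k$ for all $\theta,K$, then $Z\le k$ everywhere.
\item[(ii)] If $\sup_{A_S}|Z-k|\to0$ for all $\theta,K$, then $Z\equiv k$, that is $u=\vp(t-p\cdot x+k)$.
\end{itemize}
In particular, $\sup_{A_S}Z$ cannot tend to $-\infty$ for all $\theta,K$.
\end{prop}

At time $-S$ the front is only located up to $o(S)$. We therefore need barriers which, unlike the classical ones of Fife and McLeod \cite{FM}, absorb a shift proportional to $S$.

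\begin{lem}(Barriers absorbing large shifts)\label{lem:barrier}
There are $\delta,\eta>0$ and an increasing Lipschitz function $\rho$, with $\rho(0)=0$, such that the following holds for all $S>0$. Let
$$
H(z,t):=\delta\ln\big(1+e^{\rho(z)-\eta(t+S/2)}\big).
$$
Then $|H_z|\le\frac12$ and, for any $k'\in\R$, the functions $\zeta^\pm(t,x)$ defined by $\zeta^\pm\mp H(\zeta^\pm,t)=\ell+k'$ satisfy $\pm\mathcal L\zeta^\pm\ge0$.
\end{lem}

\begin{proof}
Put $\rho'(z):=4\eta p^{-2}\int_z^\infty\exp\big(-\int_z^y(p^{-2}-2g)\big)dy$, or $\rho':=4\eta$ if $p=0$. Then
$$
(1-2p^2g)\rho'-p^2\rho''=4\eta .
$$
Since $1-2p^2g$ has positive limits at $\pm\infty$, both $\rho'$ and $\rho''$ are uniformly $O(\eta)$. We fix $\eta$ such that $p^2\rho'^2\le\eta$. With $h:=1-e^{-H/\delta}\in(0,1)$ we have
$$
H_t=-\delta h\eta,\qquad H_z=\delta h\rho',\qquad H_{zz}=\delta h\big(\rho''+(1-h)\rho'^2\big),
$$
and
$$
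\partial_t\zeta^\pm=\frac{1\pm H_t}{1\mp H_z},\qquad\nabla\zeta^\pm=\frac{-p}{1\mp H_z},\qquad\Delta\zeta^\pm=\frac{\pm p^2H_{zz}}{(1\mp H_z)^3}.
$$
It follows that
$$
\pm\mathcal L\zeta^\pm=\delta h\Big[(1-2p^2g)\rho'-p^2\rho''-\eta-p^2(1-h)\rho'^2+O(\delta)\Big]\ge\delta h\,[2\eta+O(\delta)],
$$
which is nonnegative if $\delta$ is small.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:tail}.} We first look behind the front, and claim that for $t=-S$ and $|x|\le KS$,
\begin{equation}\label{wake}
z\le\max(\ell,0)+o(S),\qquad\text{ and }\qquad z\ge\ell-o(S)\ \text{ if }\ell\ge\theta S .
\end{equation}
The function $w:=1-u$ solves $\partial_tw-\Delta w+\frac{f(u)}{1-u}w=0$, and the coefficient is close to $\nu+p^2\nu^2$ where $u$ is close to $1$. Let $0<\nu_1<\nu<\nu_2$. Choose $\ep,c_1>0$ small, then $C_1$ large, and put
$$
\overline w:=e^{-\nu_1(\ell-\ep\langle x\rangle-C_1)},\qquad\underline w:=c_1e^{-\nu_2(\ell+\ep\langle x\rangle+C_1)^+}.
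$$
Where $w>\overline w$ we have $\ell>\ep\langle x\rangle+C_1$. By \eqref{X} and \eqref{slope}, $u$ is close to $1$ there, and $\overline w$ is a supersolution. Where $w<\underline w$ we have $u>1-c_1>\lambda_0$, hence $\ell+\ep\langle x\rangle+C_1>0$, and $\underline w$ is a subsolution. Thus $(w-\overline w)^+$ and $(\underline w-w)^+$ are bounded subsolutions of $\partial_t-\Delta+\nu/2$ in $\R^{1+N}$, and they vanish. Since $-\ln(1-\vp(z))\sim\nu z$ as $z\to+\infty$, we get \eqref{wake} by letting $\nu_1,\nu_2\to\nu$ and $\ep\to0$.

We now fix $K$ with $K^2>4L$, where $L=\|f'\|_\infty$, and $\theta$ so small that $7\theta\|\rho'\|_\infty\le\eta/4$ and $9\theta\le\delta\eta/4$. Then
\begin{equation}\label{Hlarge}
H(z,-S)\ge\delta\big(\rho(z)+\eta S/2\big)\ge9\theta S\quad\text{ for }z\ge-7\theta S .
\end{equation}

To prove (i), let $k'>k$. We claim that $Z\le k'+H(z,-S)$ for $t=-S$, $|x|\le KS$ and large $S$. This is clear on $A_S$, and wherever $Z\le k'$. At the other points we have $z\ge-\theta S+k'$, while $Z\le\theta S+o(S)$ by \eqref{wake}, so that \eqref{Hlarge} gives the claim. It means that $u\le\vp(\zeta^+)$ in this ball at time $-S$. As $\vp(\zeta^+)$ is a supersolution of \eqref{eq}, we obtain
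$$
u(t,x)\le\vp(\zeta^+(t,x))+e^{L(t+S)}e^{(t+S)\Delta}\mathbf 1_{\{|\cdot|>KS\}}(x),\quad t>-S .
$$
Fix $(t,x)$ and let $S\to\infty$. The last term tends to $0$, and $\zeta^+\to\ell+k'$. Hence $Z\le k'$, which proves (i).

For (ii) we also need a lower bound near the front. Let $|x|\le KS$ with $|\ell(-S,x)|\le\theta S$, and let $S':=(1+3\theta)S$. For $|y-x|\le\theta S/(1+|p|)$ we have $-5\theta S\le\ell(-S',y)\le-\theta S$. These points $(-S',y)$ belong to $A_{S'}(\theta/4,K+1)$, so that $u(-S',y)\ge\vp(-6\theta S)$ for large $S$. Since $u$ is a supersolution of the heat equation, \eqref{tails} gives
$$
u(-S,x)\ge(1-o(1))\vp(-6\theta S)\ge\vp(-7\theta S).
$$
Together with \eqref{wake}, this shows that $z\ge-7\theta S$ and $Z\ge-8\theta S$ in the part of the ball outside $A_S$. For $k'<k$, we deduce from \eqref{Hlarge} that $Z\ge k'-H(z,-S)$ in the whole ball. Comparison with $\vp(\zeta^-)$ gives $Z\ge k'$ as above. \qed

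\section{The tail in the nondegenerate case}\label{s:nondeg}

We prove Theorem \ref{th:liouville} when $r:=f'(0)>0$. As in \cite{HN01,GWZ}, where $f$ is concave, we associate with $u$ a solution of the linearized equation. Without concavity, this first requires the bound
\begin{equation}\label{expbound}
u\le C_{\mu,\ep}\,e^{\mu\ell+\ep|x|},\quad\forall\mu\in(0,g_0),\ \forall\ep>0 .
\end{equation}

To prove it, let $\xi:=2g_0p$ and $m:=1-p\cdot\xi>0$, so that $r-|\xi|^2/4=g_0m$. Let $0<\mu_1<g_0$. Choose $r'<r$ and a large ball whose principal Dirichlet eigenpair $(\Lambda,\psi)$ satisfies $r'-|\xi|^2/4-\Lambda\ge\mu_1m$. Then the multiples of
$$
e^{\mu_1mt}e^{-\xi\cdot(x-\xi t)/2}\psi(x-\xi t)
$$
are subsolutions of \eqref{eq}, as long as they stay in an interval $[0,s_1]$ on which $f(s)\ge r's$. Given $(t_0,x_0)$, write $u(t_0,x_0)=e^{-\mu_1ms}$. By the Harnack inequality, $u(t_0+1,x_0+\cdot)\ge cu(t_0,x_0)$ in the ball. Comparison gives $u(t_0+1+s,x_0+\xi s)\ge c'$, with $c'>0$ independent of $(t_0,x_0)$. By the Harnack inequality and the hair trigger effect \cite{AW}, $u$ exceeds $\lambda_0$ at this place a bounded time later. Hence $\tau(x_0+\xi s)\le t_0+s+C$, and \eqref{slope} gives, for any $\ep_1>0$,
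$$
(m+\ep_1|\xi|)\,s\ge-\ell(t_0,x_0)-\ep_1|x_0|-C_{\ep_1}.
$$
As $u\le1$, estimate \eqref{expbound} follows by taking $\mu_1$ close to $g_0$ and $\ep_1$ small.

Now let $\mu>g_0$ be close to $g_0$, so that $\mu<(1+a)g_0$ and $\mu>p^2\mu^2+r$. For small $\ep$, the function $E:=e^{\mu\ell+\ep\langle x\rangle}$ satisfies $(\partial_t-\Delta-r)E\ge cE$ with $c>0$. By \eqref{expbound}, $|ru-f(u)|\le Cu^{1+a}\le CE$. Duhamel's formula thus shows that
$$
w(t):=\lim_{s\to-\infty}e^{(t-s)(\Delta+r)}u(s)
$$
exists, is a nonnegative entire solution of $\partial_tw=\Delta w+rw$, and satisfies
\begin{equation}\label{uw}
|u-w|\le C_{\mu,\ep}\,e^{\mu\ell+\ep|x|}.
\end{equation}
Write $w=e^{g_0\ell}h(t,x-\xi t)$. Then $h$ is a nonnegative entire solution of the heat equation. By Widder's theorem, see \cite{LinZ}, $h(t,y)=\int e^{k\cdot y+|k|^2t}\,d\pi(k)$ for some nonnegative measure $\pi$. Letting $\mu\to g_0$ and $\ep\to0$ in \eqref{expbound} and \eqref{uw}, we see that $h(0,\cdot)$ grows more slowly than any exponential. Hence $\pi$ is supported in $\{0\}$, and $h$ is a constant $M\ge0$.

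Taking $\ep K<(\mu-g_0)\theta$ in \eqref{uw}, we get $u=(M+o(1))e^{g_0\ell}$ uniformly on $A_S$. If $M=0$, then \eqref{tails} gives $\sup_{A_S}Z\to-\infty$, which is impossible. Hence $M>0$, and Proposition \ref{prop:tail} (ii) applies. \qed

\section{The tail in presence of an Allee effect}\label{s:allee}

We finally prove Theorem \ref{th:liouville} under \eqref{allee}. Call $d:=\tau(x)-t$ the {\it depth} of a point. At a large depth $d$, and on the scale $\sqrt d$, the solution turns out to be close to the flat function $\kappa d^{-b}$. A derivative $\partial_iu$ then behaves on this scale either like a constant or like a linear form. The second behavior singles out the origin, and it is excluded by stationarity. The first one makes $\partial_iu$ proportional to $\partial_tu$.

We use two Liouville theorems for $\partial_tU=\Delta U+rU^\beta$, both valid when $(N-2)\beta<N+2$.
\begin{itemize}
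\item[(Q)] (Quittner \cite[Theorem 1]{Qui}) There is no positive solution in $\R\times\R^N$.
\item[(MZ)] (Merle and Zaag \cite[Corollary 1.6]{MZ}) A solution in $(-\infty,0)\times\R^N$ with $0\le U\le C|t|^{-b}$ does not depend on $x$.
\end{itemize}

\subsection{The tail is flat}

Distances are here parabolic, $|x-y|+|t-s|^{1/2}$, and $Q_R$ is the ball of radius $R$ centered at the origin. The next proof combines the doubling method of \cite{PQS} with an energy iteration inspired by \cite{Qui}. See \cite{QS} for related Liouville theorems without scale invariance.

\begin{lem}(Upper bound on the tail)\label{lem:upper}
We have $u\le Cd^{-b}$ for $d\ge1$.
\end{lem}

\begin{proof}
We first claim that there are $\lambda_1\in(0,\lambda_0)$ and $C$ such that any entire solution $U$ of \eqref{eq} satisfies
\begin{equation}\label{doubling}
U\le C(1+D)^{-2b},\qquad D:=\mathrm{dist}\,(\cdot,\{U\ge\lambda_1\}).
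\end{equation}
Otherwise there are entire solutions $U_n$, and points at which $M_n\,\mathrm{dist}(\cdot,\{U_n\ge1/n\})>2n$, where $M_n:=U_n^{1/(2b)}$. By \cite[Lemma 5.1]{PQS}, one of these points, say $X_n$, also satisfies $M_n\le2M_n(X_n)$ within distance $n/M_n(X_n)$. Since $U_n(X_n)\to0$, a rescaling around $X_n$ gives in the limit a solution which contradicts (Q).

Next we show that an entire solution $U\le\lambda_0$ satisfies $U<\lambda_1$. If not, let $\Sigma$ be a maximal $1$-separated subset of $\{U\ge\lambda_1\}$, which we may assume to contain the origin. Let $n(R):=\#(\Sigma\cap Q_R)$, so that $1\le n(R)\le CR^{N+2}$ for $R\geq 1$. Since $0$ and $1$ are the only steady states, compactness gives $R_0,c>0$ such that $\iint_{X+Q_{R_0}}U_t^2\ge c$ for all $X\in\Sigma$. Multiplying \eqref{eq} by $U_t\zeta^2$ and then by $U\zeta^2$, with cut-off functions $\zeta$, we get for large $R$
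$$
n(R)\le C\iint_{Q_{2R}}U_t^2\le\frac C{R^2}\iint_{Q_{3R}}\big(|\nabla U|^2+U^{\beta+1}\big)\le\frac C{R^2}\iint_{Q_{4R}}\Big(U^{\beta+1}+\frac{U^2}{R^2}\Big).
$$
In $Q_{4R}$ we have $D\le4R$, so that the last integrand is at most $C(1+D)^{-4b-2}$ by \eqref{doubling}. Also $|\{D\le\varrho\}\cap Q_{4R}|\le C\varrho^{N+2}n(9R)$ for $\varrho\ge1$. Summing over dyadic values of $\varrho$, we obtain
$$
n(R)\le CR^{-2}\,n(9R)\sum_{1\le2^j\le8R}2^{j(N-4b)}=o(1)\,n(9R),
$$
because $N-4b<2$ by \eqref{allee}. This contradicts the polynomial growth of $n$.

By \eqref{X} and compactness, it follows that $u<\lambda_1$ at all points of depth larger than some $d_1$. As $\tau$ is Lipschitz, a point of large depth $d$ is at distance at least $c\sqrt d$ from the points of depth at most $d_1$. We conclude by \eqref{doubling}.
\end{proof}

\begin{lem}(Flatness)\label{lem:flat}
For $d\ge1$ we have $|\nabla u|\le Cd^{-b-1/2}$ and $|\partial_tu|\le Cd^{-b-1}$. Moreover,
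\begin{equation}\label{flat}
s^bu(st,\sqrt s\,y)\to\kappa|t|^{-b}\quad\text{ in }C^{1,2}_{loc}((-\infty,0)\times\R^N),\ \text{ as }s\to\infty .
\end{equation}
\end{lem}

\begin{proof}
Let $s_n\to\infty$ and $x_n\in\R^N$. By Lemma \ref{lem:upper} and parabolic estimates, a subsequence of $s_n^bu(\tau(x_n)+s_nt,x_n+\sqrt{s_n}\,y)$ converges in $C^{1,2}_{loc}(\{t<0\})$. By (MZ) the limit does not depend on $y$. This gives the two bounds, as well as $\Delta u=o(d^{-b-1})$. Hence the bounded function $w(s,x):=s^bu(\tau(x)-s,x)$ satisfies
\begin{equation}\label{odew}
s\,\partial_sw=bw-rw^\beta+o(1)\quad\text{ as }s\to\infty,\text{ uniformly in }x .
\end{equation}
On $A_S$ both $d$ and $|\ell|$ are of order $S$. If $\sup_xw(s,x)$ tended to $0$, then \eqref{tails} would give $\sup_{A_S}Z\to-\infty$, which is impossible. Hence there is $\ep\in(0,\kappa)$ such that $w(s_0,x_0)\ge\ep$ for some points $(s_0,x_0)$ with $s_0$ arbitrarily large. The function $bw-rw^\beta$ is positive in $(0,\kappa)$ and negative in $(\kappa,+\infty)$. If $s_0$ is large enough, \eqref{odew} thus shows that $w(s,x_0)\ge\ep$ for $s\ge s_0$, and then that $w(s,x_0)\to\kappa$. Therefore any limit of the left side of \eqref{flat}, which is a flat solution, equals $\kappa$ at $t=-1$. This proves \eqref{flat}.
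\end{proof}

\subsection{The derivatives are proportional in the tail}

\begin{lem}(A vanishing derivative)\label{lem:q}
Almost surely, there are $q\in\R^N$ and $c,C>0$ such that
\begin{equation}\label{q}
|\nabla u+q\,\partial_tu|\le Ce^{-cd}\quad\text{ for }d\ge2 .
\end{equation}
\end{lem}

\begin{proof}
{\it Step 1: removing the front.} Let $\Gamma:=\{t\le-2,\ |x|\le|t|/(2C_0)\}$, a cone in which $d\ge|t|/2$. The potential $\tilde V:=f'(u)\mathbf 1_\Gamma$ satisfies $|\tilde V|\le C/|t|$. Hence the propagator of $\partial_t-\Delta-\tilde V$ satisfies
$$
|\mathcal S(t,t')h|\le(t'/t)^Ce^{(t-t')\Delta}|h|,\quad t'\le t\le-2 .
$$
Let $G_s$ be the heat kernel and $\|h\|_t^2:=\int h^2G_{|t|}$. By Jensen's inequality, $\|e^{(t-t')\Delta}h\|_t\le\|h\|_{t'}$.

Let $v$ be a linear combination of the first derivatives of $u$. It is a bounded solution of $\partial_tv=\Delta v+f'(u)v$. The source $(f'(u)-\tilde V)v$ is supported outside $\Gamma$, and at time $t'$ this set has Gaussian measure $O(e^{-c|t'|})$. By Duhamel's formula, $\tilde v(t):=\lim_{t'\to-\infty}\mathcal S(t,t')v(t')$ exists, solves $\partial_t\tilde v=\Delta\tilde v+\tilde V\tilde v$, and satisfies
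\begin{equation}\label{vtilde}
\|(v-\tilde v)(t)\|_t+|(v-\tilde v)(t,0)|\le Ce^{-c|t|}.
\end{equation}

{\it Step 2: two possible behaviors.} This step is a standard invariant cone argument, in the spirit of \cite{FK,MZ}. In the time variable $-\ln|t|$, the function $|t|^{b+1}\tilde v(t,\sqrt{|t|}\,y)$ evolves in $\mathcal H:=L^2(G_1dy)$ with generator
$$
\mathcal G+\big(|t|\tilde V-b-1\big),\qquad\mathcal G:=\Delta-\tfrac12y\cdot\nabla .
$$
The operator $\mathcal G$ is self-adjoint with compact resolvent, and its eigenvalues are $-j/2$, $j\ge0$. We denote the spectral projections by $\Pi_j$. The range of $\Pi_0$ consists of the constants, and that of $\Pi_1$ of the linear forms. The remaining potential is bounded, and it tends to $0$ locally uniformly as $t\to-\infty$, by \eqref{flat} and $r\beta\kappa^{\beta-1}=b+1$. Its product with the compact operator $e^{s\mathcal G}$, $s>0$, therefore tends to $0$ in norm. Let $s_n:=e^n$ and $W_n(y):=s_n^{b+1}\tilde v(-s_n,\sqrt{s_n}\,y)$. By Duhamel's formula,
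$$
W_n=(e^{\mathcal G}+\mathcal B_n)W_{n+1},\qquad\|\mathcal B_n\|\to0,
$$
where $\mathcal B_n$ does not depend on $v$. Lemma \ref{lem:flat} and \eqref{vtilde} give $\|W_n\|\le Ce^{n/2}$.

Assume $\tilde v\not\equiv0$, so that $W_n\ne0$ for large $n$. For $j=0,1$, let $\varrho^j_n:=\|\Pi_{>j}W_n\|/\|\Pi_{\le j}W_n\|\in[0,+\infty]$. By the spectral gap, for each $M\ge1$ there are $n_M$ and $\ep_n\to0$, independent of $v$, such that for $n\ge n_M$,
\begin{equation}\label{cone}
W_{n+1}\ne0,\ \ \varrho^j_{n+1}\le M\quad\Longrightarrow\quad W_n\ne0,\ \ \varrho^j_n\le e^{-1/4}\varrho^j_{n+1}+\ep_n\le M .
\end{equation}
If $\liminf\varrho_n^j<+\infty$, then \eqref{cone} shows that $\varrho^j_n$ is bounded for large $n$, and then that $\varrho_n^j\to0$. Otherwise $\varrho_n^j\to+\infty$, and $\|W_{n+1}\|\ge(e^{(j+1)/2}-o(1))\|W_n\|$. For $j=1$ this is excluded by the growth bound. We are left with two cases.
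\begin{itemize}
\item[] Type 0: $\|W_n-\Pi_0W_n\|=o(\|W_n\|)$, and $\|W_{n+1}\|/\|W_n\|\to1$.
\item[] Type 1: $\|W_n-\Pi_1W_n\|=o(\|W_n\|)$, and $\|W_{n+1}\|/\|W_n\|\to e^{1/2}$.
\end{itemize}

{\it Step 3: almost surely, $v=\partial_iu$ is not of type 1.} Consider the stationary fields $F_n(x):=v(\tau(x)-s_n,x)$. Let $E$ be the event that there are vectors $a_n\ne0$ such that
\begin{equation}\label{linear}
F_n(\sqrt{s_n}\,y)=a_n\cdot y+o(|a_n|)\quad\text{ uniformly for }|y|\le2 .
\end{equation}
If $v$ is of type 1, then $E$ holds. Indeed, the error \eqref{vtilde} is then negligible, so that the functions $s_n^{b+1}v(s_nt,\sqrt{s_n}\,y)/\|W_n\|$ are locally bounded in $L^2$ for $-e<t<-1/e$. They solve equations with locally bounded potentials, and are thus locally equicontinuous. At $t=-1$ they approach linear forms of norm $1$. Since $\tau(\sqrt{s_n}\,y)/s_n\to0$, we get \eqref{linear}.

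Let $\delta>0$, and let $E_n$ be the event $\{|F_n(0)|<\delta\sup_{|x|\le\sqrt{s_n}}|F_n(x)|\}$. By \eqref{linear}, $\PP(E\setminus E_n)\to0$. For an event $E'$, let $\pi_n(E')$ be the proportion of the points $x\in B_{\sqrt{s_n}}$ such that $\Theta_x(u,\tau)\in E'$. On $E$ and for large $n$, a point $x=\sqrt{s_n}\,y$ counted in $\pi_n(E_n)$ satisfies $|a_n\cdot y|\le3\delta|a_n|$. Hence $\limsup\pi_n(E_n)\le C\delta$ on $E$. The mean ergodic theorem now gives
$$
\PP(E)^2=\lim\EE\big[\mathbf 1_E\,\pi_n(E)\big]\le\limsup\Big(\EE\big[\mathbf 1_E\,\pi_n(E_n)\big]+\PP(E\setminus E_n)\Big)\le C\delta .
$$
As $\delta$ is arbitrary, $\PP(E)=0$.

{\it Step 4: conclusion.} For $v=\partial_tu$, Lemma \ref{lem:flat} gives $W_n\to b\kappa$, so that $\partial_tu$ is of type 0. With Step 3, this shows that almost surely $\|W_n\|\le e^{o(n)}$ for every linear combination $v$. Hence either $\tilde v\equiv0$ or $v$ is of type 0. In the second case $\Pi_0W_{n_1}\ne0$, by \eqref{cone} with $j=0$ and $M=1$. We can thus choose $q_i$ such that $\Pi_0W_{n_1}=0$ for $v=\partial_iu+q_i\partial_tu$, and then $\tilde v\equiv0$. By \eqref{vtilde}, $\|v(t)\|_t\le Ce^{-c|t|}$.

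We now repeat Step 1 for this $v$, with the origin moved to any point $(\tau(x_0),x_0)$. The constants in \eqref{vtilde} do not depend on $x_0$. For fixed $(t,x_0)$, the Cauchy-Schwarz inequality gives $e^{(t-t')\Delta}|v(t')|(x_0)\le C\|v(t')\|_{t'}$ as $t'\to-\infty$. This is exponentially small, so that the new function $\tilde v$ vanishes at $x_0$. The pointwise part of \eqref{vtilde} is then \eqref{q}.
\end{proof}

\subsection{Identification of the wave}

Let $v:=\nabla u+q\,\partial_tu$. We first show that $q=p$. If not, let $e$ be a unit vector with $\delta:=(p-q)\cdot e>0$, and let $M>0$. Along the segment $(t,x)=(-s+h\,q\cdot e,\,he)$, $0\le h\le Ms$, the derivative of $u$ is $e\cdot v$, and the depth is $s+\delta h+o(s)$ by \eqref{slope}. By \eqref{q} and \eqref{flat}, $u=(\kappa+o(1))s^{-b}$ at the end of the segment, where the depth exceeds $\delta Ms$. For large $M$ this contradicts Lemma \ref{lem:upper}.

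By Schauder estimates, the first derivatives of $v$ are also $O(e^{-cd})$. Since $\Delta u=\mathrm{div}\,v-p\cdot\partial_tv+p^2\partial_{tt}u$, the function $\psi(t):=u(t,0)$ satisfies
$$
\psi'=p^2\psi''+f(\psi)+O(e^{-c|t|})\quad\text{ as }t\to-\infty .
$$
Write $\psi=\vp(z)$ and $y:=z'-1$. By \eqref{flat} and \eqref{tails}, both $\psi'$ and $\vp'(z)$ are equivalent to $b\kappa|t|^{-b-1}$. Hence $y\to0$ and, after reducing $c$,
$$
p^2y'=\big(1-p^2g(z)(2+y)\big)y+O(e^{-c|t|})=(1+o(1))\,y+O(e^{-c|t|}).
$$
It follows that $y$ decays exponentially as $t\to-\infty$. This is immediate if $p=0$, and follows by integration backward in time otherwise. Thus $Z(t,0)$ has a finite limit $k$ as $t\to-\infty$.

Finally, let $(-S,x)\in A_S$. Along the segment which joins this point to $(\ell(-S,x),0)$, the function $\ell$ is constant and the depth is at least $\theta S/2$ for large $S$. By \eqref{q},
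$$
u(-S,x)=\psi(\ell(-S,x))+O(Se^{-c\theta S/2}).
$$
As $\vp'$ is only polynomially small in this range, we get $\sup_{A_S}|Z-k|\to0$. By Proposition \ref{prop:tail} (ii), $u=\vp(t-p\cdot x+k)$. Together with Sections \ref{s:critical}, \ref{s:line} and \ref{s:nondeg}, this proves Theorem \ref{th:liouville} in all cases, and therefore Theorem \ref{th:main}. \qed

\begin{thebibliography}{99}
\small

\bibitem{Alf} M. Alfaro, {\it Slowing Allee effect vs. accelerating heavy tails in monostable reaction diffusion equations}, Nonlinearity 30 (2017); arXiv:1505.04626.

\bibitem{AG} M. Alfaro and T. Giletti, {\it Interplay of nonlinear diffusion, initial tails and Allee effect on the speed of invasions}, arXiv:1711.10364.

\bibitem{Ang} S. Angenent, {\it The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem{AW} D. G. Aronson and H. F. Weinberger, {\it Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math. 30 (1978).

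\bibitem{BG} A. Banerjee and N. Garofalo, {\it Modica type gradient estimates for reaction-diffusion equations and a parabolic counterpart of a conjecture of De Giorgi}, arXiv:1502.05758.

\bibitem{BCZ} E. Bouin, J. Coville and X. Zhang, {\it Acceleration or finite speed propagation in weakly monostable reaction-diffusion equations}, arXiv:2312.09614.

\bibitem{Bra} M. Bramson, {\it Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc. 44 (1983).

\bibitem{DGM} A. Ducrot, T. Giletti and H. Matano, {\it Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem{FM} P. C. Fife and J. B. McLeod, {\it The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. 65 (1977).

\bibitem{FK} S. Filippas and R. V. Kohn, {\it Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992).

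\bibitem{Fis} R. A. Fisher, {\it The wave of advance of advantageous genes}, Ann. Eugenics 7 (1937).

\bibitem{GS} T. Gallay and S. Slijep\v cevi\'c, {\it Energy flow in formally gradient partial differential equations on unbounded domains}, J. Dynam. Differential Equations 13 (2001).

\bibitem{GHR} J. Garnier, F. Hamel and L. Roques, {\it Transition fronts and stretching phenomena for a general class of reaction-dispersion equations}, Discrete Contin. Dyn. Syst. 37 (2017).

\bibitem{GuoHR} H. Guo, F. Hamel and L. Rossi, {\it Reaction-diffusion equations in periodic media: convergence to pulsating fronts}, arXiv:2505.19726.

\bibitem{GWZ} H. Guo, K. Wang and M. Zhou, {\it The Hamel-Nadirashvili conjecture for the Fisher-KPP equation}, arXiv:2610.27896.

\bibitem{HadR} K. P. Hadeler and F. Rothe, {\it Travelling fronts in nonlinear diffusion equations}, J. Math. Biol. 2 (1975).

\bibitem{HNad} F. Hamel and G. Nadin, {\it Spreading properties and complex dynamics for monostable reaction-diffusion equations}, Comm. Partial Differential Equations 37 (2012).

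\bibitem{HN99} F. Hamel and N. Nadirashvili, {\it Entire solutions of the KPP equation}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{HN01} F. Hamel and N. Nadirashvili, {\it Travelling fronts and entire solutions of the Fisher-KPP equation in $\R^N$}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{HRoq} F. Hamel and L. Roques, {\it Fast propagation for KPP equations with slowly decaying initial conditions}, J. Differential Equations 249 (2010).

\bibitem{HRos} F. Hamel and L. Rossi, {\it Asymptotic one-dimensional symmetry for the Fisher-KPP equation}, arXiv:2207.05147.

\bibitem{Hen} C. Henderson, {\it Propagation of solutions to the Fisher-KPP equation with slowly decaying initial data}, Nonlinearity 29 (2016).

\bibitem{Jon} C. K. R. T. Jones, {\it Asymptotic behaviour of a reaction-diffusion equation in higher space dimensions}, Rocky Mountain J. Math. 13 (1983).

\bibitem{KPP} A. N. Kolmogorov, I. G. Petrovsky and N. S. Piskunov, {\it \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique}, Bull. Univ. \'Etat Moscou A 1 (1937).

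\bibitem{LZ} Y. Y. Li and L. Zhang, {\it Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).

\bibitem{LinZ} F. Lin and Q. S. Zhang, {\it On ancient solutions of the heat equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{MZ} F. Merle and H. Zaag, {\it Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{Mod} L. Modica, {\it A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Pol} P. Pol\'a\v cik, {\it Propagating terraces and the dynamics of front-like solutions of reaction-diffusion equations on $\R$}, Mem. Amer. Math. Soc. 264 (2020).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, {\it Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

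\bibitem{Qui} P. Quittner, {\it Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. 170 (2021); arXiv:2003.13223.

\bibitem{QS} P. Quittner and Ph. Souplet, {\it Liouville theorems and universal estimates for superlinear parabolic problems without scale invariance}, preprint (2024).

\bibitem{Sli} S. Slijep\v cevi\'c, {\it Ergodic attractors and almost-everywhere asymptotics of scalar semilinear parabolic differential equations}, arXiv:1608.05540.

\bibitem{Uch} K. Uchiyama, {\it The behavior of solutions of some non-linear diffusion equations for large time}, J. Math. Kyoto Univ. 18 (1978).

\bibitem{Yan} E. Yanagida, {\it Irregular behavior of solutions for Fisher's equation}, J. Dynam. Differential Equations 19 (2007).

\end{thebibliography}

\end{document}
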